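\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\codim}{codim}

\title{An explicit exponent for Birch's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lampert, Snowden and Ziegler showed that $s$ forms of odd degrees at most $d$ over a number field $K$ have a nontrivial common zero once the number of variables exceeds $As^B$, with unspecified constants $A,B$ depending on $d$. We prove that $B=(3d)^{d(d+1)}$ is admissible, with $A$ depending on $d$ and $[K:\Q]$. The proof makes no use of strength or regularization. Instead, Tverberg's theorem is used to factor out the even degree forms which obstruct diagonalization. We also strengthen their conclusion, keeping a polynomial (but not explicit) bound: the zero locus contains an affine space over $K$ of polynomial codimension, and the number of its integral points of bounded height is at least of the order this dimension predicts.
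\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $\kappa$, let $f_1,\ldots,f_s\in K[x_1,\ldots,x_n]$ be forms of odd degrees $\le d$, and let $Z\subset\A^n$ be their zero locus. We assume throughout that $d\ge 3$. A theorem of Birch \cite{Birch-odd} says that $Z(K)\neq\{0\}$ when $n$ is large. Write $N_K(d,s)$ for the least number of variables which guarantees this.

Good estimates are available for cubic forms. Schmidt \cite{Sch-cubics} obtained $N_\Q(3,s)\ll s^5$, Dietmann \cite{Diet-cubics} lowered the exponent to $4$, and Dietmann and Wooley \cite{DW} recently showed that $N_\Q(3,s)\le 30s^2+1$. In higher degree, Wooley's explicit bounds grow faster than exponentially in $s$ for quintics \cite{Wool-quintic}, and far faster beyond that \cite{Wool-explicit}. Lampert, Snowden and Ziegler \cite{LSZ} proved that the true growth is polynomial. They showed that
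\begin{equation}\label{eq:LSZ}
\codim_{\A^n}\overline{Z(K)}<As^B
\end{equation}
for some $A,B$ depending only on $d$, where the bar denotes Zariski closure. Their exponent comes out of several nested inductions, and no value is given for it. We know of no explicit exponent in the literature for any $d\ge5$.

Our main result provides one in every degree. As in Birch's original theorem, we find linear spaces of zeros.

\begin{theorem}\label{thm:main}
Let $B=(3d)^{d(d+1)}$. There is a constant $A=A(d)$ such that if $n\ge A(\kappa sm)^B$, then $f_1,\ldots,f_s$ vanish on an $m$-dimensional subspace of $K^n$. Moreover,
\[
\codim_{\A^n}\overline{Z(K)}<N_K(d,s)\le A(\kappa s)^B.
\]
\end{theorem}

Our second result strengthens the conclusion of \eqref{eq:LSZ}. It applies in both of the settings of \cite{LSZ}.

\begin{definition}\label{def:setting}
A field $K$ is a \emph{Brauer field} if for each $j$ there is an integer $\phi_j$ such that all diagonal forms of degree $j$ in $\phi_j$ variables over $K$ have a nontrivial zero. We call a system of forms of degrees $\le d$ over $K$ \emph{admissible with parameter $r$} in either of the following cases:
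\begin{enumerate}
\item $K$ is a number field, all the degrees are odd, and $r=1$;
\item $K$ is a Brauer field of characteristic zero, and $r=\phi_2+\ldots+\phi_d$.
\end{enumerate}
\end{definition}

Totally imaginary number fields are Brauer, with $r$ bounded in terms of $d$ (see \cite{Wooley} and \cite[Theorem 1.3]{LSZ}). For a vector $x$ over a number field, let $|x|$ be the largest absolute value of a conjugate of a coordinate of $x$.

\begin{theorem}\label{thm:count}
There are constants $A'=A'(d)$ and $B'=B'(d)$ with the following property. If $Z\subset\A^n$ is the zero locus of $s$ forms which are admissible with parameter $r$, then there is an integer $c\le A'(s+r)^{B'}$ such that:
\begin{enumerate}
\item $Z$ contains a closed subvariety which is isomorphic to $\A^{n-c}$ over $K$.
\item If $K$ is a number field, then
\[
\#\{x\in\cO_K^n: x\in Z,\ |x|\le P\}\gg P^{\kappa(n-c)}\qquad (P\ge1),
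\]
where the implied constant depends on $K$ and on the forms.
\end{enumerate}
\end{theorem}

Part (1) implies Theorems 1.1 and 1.3 of \cite{LSZ}. Part (2) is Schmidt's lower bound for the number of integer zeros \cite{Schmidt}, with the recursively defined loss in the exponent replaced by a polynomial in $s$.

The statement one would most like is $N_K(d,s)\ll_d s$. This would be optimal, since norm forms of division algebras give $N_K(d,s)>sd^2$ for odd $d$. We do not prove it. Our exponent is also much larger than the exponent $2^{d-1}$ known over Brauer fields \cite{LS,Wooley}, and unlike \eqref{eq:LSZ}, the bound in theorem \ref{thm:main} depends on $\kappa$. Theorem \ref{thm:count} is uniform in $K$, but its proof uses \cite{LSZ}, so $B'$ is not explicit.

The two theorems rest on the following pair of results, whose terminology is explained in section \ref{sec:deduce}.

\begin{theorem}\label{thm:multi}
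Let $1\le k\le d$ and $e_k=(5d)^kk!$. There is a constant $C=C(d)$ with the following property. Consider at most $E$ multi-diagonal forms on $(\Q^N)^m$, where $E\ge1$. Suppose that each has odd degree $\le d$ and involves at most $k$ of the $m$ blocks. If $N\ge CE^{e_k}$, then they have a common rational zero $(v_1,\ldots,v_m)$ in which every $v_l$ is nonzero.
\end{theorem}

What matters here is that $N$ does not depend on $m$. The natural approach is to choose $v_1,v_2,\ldots$ in turn, but a form may have even degree in its last block, and be definite there. Birch's remedy is to solve such an equation in an earlier block, which leads to a recursion whose depth grows with $m$. We show that the last block can be split off as a factor. The depth of our recursion is therefore $k$.

\begin{theorem}\label{thm:lift}
There are constants $C,D,C',D'$, depending only on $d$, with the following property. Let $\cF$ be a tower on $K^n$ which is admissible with parameter $r$ and absolutely $(C,D,r)$-strong. Then there is a subspace $W\subset K^n$ of dimension at most $C'|\cF|^{D'}$ such that $K^n$ can be corrected into $Z(\cF)(K)$ along $W$.
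\end{theorem}

Several of the ideas we use have earlier sources. The deduction of theorem \ref{thm:main} is a variant of the diagonalization method of Brauer \cite{Brauer} and Birch \cite{Birch-odd}. Tverberg's theorem was used by Knill, Laflamme and Viola \cite{KLV} to make Hermitian forms proportional on a subspace. Working with many disjoint bases of coefficient vectors is standard for diagonal equations, see \cite{LPW}. The proof of theorem \ref{thm:lift} uses the principle that forms of high strength restrict to any prescribed forms, which is due to Kazhdan and Ziegler \cite{KZ}. Bik, Draisma and Snowden \cite{BDS} used restrictions of a special shape to prove density of rational points.

Section \ref{sec:deduce} derives theorems \ref{thm:main} and \ref{thm:count}. Section \ref{sec:prelim} deals with diagonal forms, and the last two sections prove theorems \ref{thm:multi} and \ref{thm:lift}.

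\section{Deduction of theorems \ref{thm:main} and \ref{thm:count}}\label{sec:deduce}

We take theorems \ref{thm:multi} and \ref{thm:lift} for granted in this section.

\subsection{Reducing the width}

\begin{definition}
Write a point of $(\Q^N)^m$ as $(x_1,\ldots,x_m)$, with \emph{blocks} $x_l=(x_{l,1},\ldots,x_{l,N})$. A form is \emph{multi-diagonal}, involving the blocks $l_1<\ldots<l_q$, if it has the shape
\begin{equation}\label{eq:multi}
\sum_{j_1,\ldots,j_q=1}^N c_{j_1,\ldots,j_q}\,x_{l_1,j_1}^{b_1}\cdots x_{l_q,j_q}^{b_q}
\end{equation}
for fixed positive integers $b_1,\ldots,b_q$.
\end{definition}

\begin{definition}
A form has \emph{width} $\le k$ if each of its monomials involves at most $k$ distinct variables.
\end{definition}

Every form of degree $\le d$ has width $\le d$. Forms of width $\le1$ are diagonal, and a form of positive degree and width $\le0$ is zero.

\begin{lemma}\label{lem:width}
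Let $1\le k\le d$, and let $f_1,\ldots,f_s\in\Q[x_1,\ldots,x_n]$ be forms of odd degrees $\le d$ and width $\le k$. Suppose that
\[
n\ge m\left\lceil C(2^dsm^k)^{e_k}\right\rceil,
\]
with $C$ as in theorem \ref{thm:multi}. Then there are linearly independent $v_1,\ldots,v_m\in\Q^n$ such that each form $f_i(t_1v_1+\ldots+t_mv_m)$ has width $\le k-1$ in $t_1,\ldots,t_m$.
\end{lemma}

\begin{proof}
Form $m$ disjoint blocks of $N=\lceil C(2^dsm^k)^{e_k}\rceil$ variables, and set the remaining variables to zero. Take $I=\{l_1<\ldots<l_k\}\subset\{1,\ldots,m\}$ and positive integers $b=(b_1,\ldots,b_k)$ with sum $\deg f_i$. Let $f_{i,I,b}$ be the part of $f_i$ which has degree $b_a$ in block $l_a$ for every $a$. A monomial of $f_{i,I,b}$ meets $k$ blocks and involves at most $k$ variables, so it involves exactly one variable from each of these blocks. Thus $f_{i,I,b}$ is multi-diagonal, of odd degree.

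There are at most $2^dsm^k$ such forms. By theorem \ref{thm:multi} they have a common zero $(v_1,\ldots,v_m)$ with all $v_l\ne0$. As vectors in $\Q^n$ the $v_l$ have disjoint supports, so they are independent. The form $f_i(\sum t_lv_l)$ has width $\le k$, and the coefficient of $t_{l_1}^{b_1}\cdots t_{l_k}^{b_k}$ in it is $f_{i,I,b}(v_1,\ldots,v_m)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Expanding the coefficients in a basis of $K/\Q$ turns $f_1,\ldots,f_s$ into $\kappa s$ rational forms. If these vanish on a subspace of $\Q^n$, then the $f_i$ vanish on its $K$-span. For the first assertion we may therefore take $K=\Q$.

Define
\[
n_0=m,\qquad n_k=n_{k-1}\left\lceil C(2^dsn_{k-1}^k)^{e_k}\right\rceil\quad(1\le k\le d).
\]
If $n\ge n_d$, apply lemma \ref{lem:width} for $k=d,d-1,\ldots,1$ in turn, passing from $n_k$ variables to $n_{k-1}$. We arrive at a subspace of dimension $m$ on which the forms have width $\le0$, and hence vanish.

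We have $n_k\ll_d(sm)^{w_k}$, where $w_0=1$ and
\[
w_k=w_{k-1}+e_k(1+kw_{k-1})\le(k+2)e_kw_{k-1}.
\]
For $d\ge\max(3,k)$ we have $(k+2)k!\le(9d/5)^k$. This is clear for $k=1,2$, and for $k\ge3$ it follows from $k+2\le(9/5)^k$ and $k!\le d^k$. Hence $(k+2)e_k\le(3d)^{2k}$, and
\[
w_d\le\prod_{k=1}^d(3d)^{2k}=(3d)^{d(d+1)}.
\]
This proves the first assertion. We may take $A$ to be an integer, and then $m=1$ gives the bound for $N_K(d,s)$.

Finally, let $c$ be the codimension of the cone $\overline{Z(K)}$. A general subspace of dimension $c$ meets this cone only at the origin. Since $K$-points are dense in the Grassmannian, there is such a subspace defined over $K$. The forms have no nontrivial $K$-zero on it, so $c<N_K(d,s)$.
\end{proof}

\subsection{Passing to a strong tower}

We recall the language of \cite{LSZ}, in the case that we need.

\begin{definition}
A \emph{tower} is a sequence $\cF=(\cF_1,\ldots,\cF_h)$, where the \emph{layer} $\cF_i$ is a tuple of $s_i\ge1$ forms of degree $d_i$, and $1\le d_1<\ldots<d_h\le d$. We write $|\cF|=s_1+\ldots+s_h$, and $Z(\cF)$ for the zero locus. The \emph{absolute relative strength} of $\cF_i$ is the infimum of the $\rho\ge0$ for which some nontrivial $\overline K$-linear combination of $\cF_i$ is congruent to $g_1g_1'+\ldots+g_\rho g_\rho'$ modulo the ideal $(\cF_1,\ldots,\cF_{i-1})$. Here the $g_a,g_a'$ are forms over $\overline K$ of degree less than $d_i$. The tower is \emph{absolutely $(C,D,r)$-strong} if this quantity exceeds $C(s_i+\ldots+s_h+r)^D$ for every $i$.
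\end{definition}

The first part of the next theorem combines Proposition 2.4 and Theorem 1.5 of \cite{LSZ}. The second combines their Lemma 3.5 and Theorem 1.4.

\begin{theorem}[Lampert--Snowden--Ziegler]\label{thm:LSZ}\mbox{}
\begin{enumerate}
\item For any $C,D,d$ there are $A_0,B_0$ such that any $s$ forms which are admissible with parameter $r$ lie in the ideal of an absolutely $(C,D,r)$-strong tower $\cF$ over $K$. This tower is admissible with parameter $r$, and $|\cF|\le A_0(s+r)^{B_0}$.
\item There are $C_0,D_0$, depending only on $d$, such that if a tower $\cG$ is admissible with parameter $r$ and absolutely $(C_0,D_0,r)$-strong, then it generates a prime ideal over $\overline K$, and the $K$-points of $Z(\cG)$ are Zariski dense.
\end{enumerate}
\end{theorem}

When $K$ is a number field, a \emph{lattice} will mean a finitely generated $\cO_K$-submodule of $K^n$.

\begin{definition}\label{def:correct}
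Let $X,Y\subset K^n$ be subsets and let $W\subset K^n$ be a subspace. We say that $X$ \emph{can be corrected into $Y$ along $W$} if the following hold.
\begin{enumerate}
\item There is a polynomial map $\sigma:K^n\to W$ over $K$ with $y+\sigma(y)\in Y$ for all $y\in X$.
\item If $K$ is a number field, then for every lattice $\Lambda$ there are a lattice $\Lambda'$ and a constant $\gamma\ge1$ with the following property. For $P\ge1$ and $y\in X\cap\Lambda$ with $|y|\le P$, there is $y'\in Y\cap\Lambda'$ with $y'-y\in W$ and $|y'|\le\gamma P$.
\end{enumerate}
\end{definition}

Corrections compose. If $X$ can be corrected into $X'$ along $W$, and $X'$ into $X''$ along $W'$, then $X$ can be corrected into $X''$ along $W+W'$.

\begin{proof}[Proof of theorem \ref{thm:count}]
Apply theorem \ref{thm:LSZ}(1) with the constants $C,D$ of theorem \ref{thm:lift}. We get a tower $\cF$ with $Z(\cF)\subset Z$. Theorem \ref{thm:lift} then gives a subspace $W$ of dimension $c\le A'(s+r)^{B'}$ such that $K^n$ can be corrected into $Z(K)$ along $W$. Choose a complement $Y$ to $W$ in $K^n$.

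Since $K$ is infinite, the polynomials $f_i(y+\sigma(y))$ vanish identically. The graph of $\sigma|_Y$ is therefore a closed subvariety of $Z$, and it is isomorphic to $\A^{n-c}$.

Now let $K$ be a number field, and let $\Lambda=Y\cap\cO_K^n$. There are $\gg P^{\kappa(n-c)}$ points $y\in\Lambda$ with $|y|\le P$. They are distinct modulo $W$, so they give distinct zeros $y'\in\Lambda'$ with $|y'|\le\gamma P$. Multiplying these by a fixed positive integer $q$ with $q\Lambda'\subset\cO_K^n$, and rescaling $P$, gives the required count.
\end{proof}

\section{Preliminaries on diagonal forms}\label{sec:prelim}

The aim of this section is to make many diagonal forms proportional on a subspace, while keeping them diagonal.

\subsection{Solubility}

We use two known results. The first is the main theorem of \cite{Birch} and the second is from \cite{Knapp}.

\begin{proposition}[Birch]\label{prop:Birch}
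Consider $e\ge1$ rational forms of degree $b\ge2$. Suppose that the locus in affine space where their Jacobian has rank less than $e$ has codimension greater than $e(e+1)(b-1)2^{b-1}$. If they have a nonsingular common zero over $\R$ and over every $\Q_p$, then they have a nontrivial common zero over $\Q$.
\end{proposition}

\begin{proposition}[Knapp]\label{prop:Knapp}
Any $e\ge1$ diagonal forms of degree $b$ over $\Q_p$ in more than $4e^2b^2$ variables have a nontrivial common zero.
\end{proposition}

For $E\ge1$ put $t(E)=2^{d+2}d^2E^2$. When $e\le E$ and $b\le d$, this exceeds both $4e^2b^2$ and $e(e+1)(b-1)2^{b-1}$.

\begin{lemma}\label{lem:solve}
Let $1\le b\le d$ and let $H$ be a rational vector space of dimension $e\le E$. Let $(a_j)_{j\in J}$ be a nonempty finite family in $H$ which contains $t(E)$ disjoint spanning subfamilies. If $b$ is even, assume that $\sum_{j\in J}w_ja_j=0$ for some real numbers $w_j>0$. Then
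\begin{equation}\label{eq:diag}
\sum_{j\in J}x_j^ba_j=0
\end{equation}
has a nontrivial rational solution.
\end{lemma}

\begin{proof}
This is clear if $e=0$ or $b=1$, so assume $e\ge1$ and $b\ge2$. We check the hypotheses of proposition \ref{prop:Birch}. The image of the Jacobian at $x$ is
\[
S(x)=\operatorname{span}\{a_j:x_j\neq0\}.
\]
If this is a proper subspace, then some coordinate of $x$ vanishes in each spanning subfamily. So the locus where the Jacobian drops rank has codimension at least $t(E)$.

If $b$ is even, then $x_j=w_j^{1/b}$ is a nonsingular real solution. If $b$ is odd, express minus the sum of one spanning subfamily as a linear combination of another. Taking $b$-th roots of the coefficients in the resulting relation gives a nonsingular real solution.

Among the solutions of \eqref{eq:diag} over $\Q_p$, choose $x$ with $\dim S(x)$ maximal. Suppose that $S(x)$ is a proper subspace. Each spanning subfamily then contains a vector outside $S(x)$. This gives $t(E)$ indices, none of them in the support of $x$. By proposition \ref{prop:Knapp} there is a nontrivial solution $x'$ supported on these indices. The supports are disjoint, so $x+x'$ is a solution, and $S(x+x')$ strictly contains $S(x)$. This is a contradiction, so $x$ is nonsingular.
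\end{proof}

\subsection{Making diagonal forms proportional}

The positivity required in lemma \ref{lem:solve} will come from the following theorem \cite{Tverberg}.

\begin{proposition}[Tverberg]\label{prop:Tverberg}
Any family of at least $(e+1)(M-1)+1$ points of $\R^e$ can be partitioned into $M$ parts whose convex hulls have a common point.
\end{proposition}

If the points are rational, then the intersection of the convex hulls is a nonempty rational polytope. So the common point may be chosen rational.

\begin{definition}
A \emph{disjoint subspace} of $\Q^N$ is a subspace together with a basis whose members have pairwise disjoint supports.
\end{definition}

We always use the coordinates given by this basis. A diagonal form restricts to a diagonal form on a disjoint subspace, and a disjoint subspace of a disjoint subspace is again disjoint.

\begin{lemma}\label{lem:prop}
There is an integer $c_0=c_0(d)$ with the following property. Consider at most $E$ diagonal forms of degree $b\le d$ on $\Q^N$, where $N\ge c_0E^5M$ and $E,M\ge1$. Then there is a disjoint subspace of dimension $M$ on which they are all scalar multiples of a single diagonal form. If $b$ is odd, we can arrange that they all vanish on it.
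\end{lemma}

\begin{proof}
Write the system as $\sum_{j=1}^Nx_j^ba_j$ with $a_j\in\Q^E$. Put $t=t(E)$ and $T=t(E+1)M$. We choose $c_0$ so that $N\ge E^2T+M$.

Choose disjoint sets of indices $J_1,\ldots,J_{ET}$ in turn, so that $J_i$ indexes a basis of the span $H_i$ of the vectors which have not been used before. This uses at most $E^2T$ indices, and $H_1\supset H_2\supset\ldots$. If some $H_i$ is zero, then at least $M$ of the $a_j$ are zero, and a coordinate subspace will do. Otherwise the dimensions of the $H_i$ lie in $\{1,\ldots,E\}$, so $T$ of these spaces equal the same space $H$. Group the corresponding $T$ bases of $H$ into $(E+1)M$ \emph{packets} of $t$ bases each.

If $b$ is odd, apply lemma \ref{lem:solve} to $M$ of the packets. The resulting solutions have disjoint supports, so the system vanishes on their span.

Now suppose that $b$ is even. To each packet attach the point of $H$ which is the sum of its vectors. By proposition \ref{prop:Tverberg}, the packets can be divided into $M$ parts so that the convex hulls of the attached points have a common point $u\in H$. For the $i$-th part, write $u$ as a convex combination of its points, and discard the packets whose coefficient is zero. Let $I_i$ be the set of indices in the remaining packets. Then $I_i$ contains $t$ disjoint bases of $H$, and
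\[
u=\sum_{j\in I_i}w_ja_j\qquad\text{with all }w_j>0.
\]
Lemma \ref{lem:solve} therefore applies to the images of $(a_j)_{j\in I_i}$ in $H/\Q u$. It gives a nonzero rational vector $v_i$, supported on $I_i$, with $\sum_jv_{i,j}^ba_j=\theta_iu$ for some $\theta_i\in\Q$.

The sets $I_1,\ldots,I_M$ are disjoint. At the point $y_1v_1+\ldots+y_Mv_M$ our system thus takes the value $(\theta_1y_1^b+\ldots+\theta_My_M^b)\,u$, as required.
\end{proof}

\begin{corollary}\label{cor:prop}
Consider at most $E$ diagonal forms of positive degrees $\le d$ on $\Q^N$, where $N\ge(c_0E^5)^dM$. Then there is a disjoint subspace of dimension $M$ on which those of odd degree vanish, while for each even $b$ those of degree $b$ are scalar multiples of a single diagonal form.
\end{corollary}

\begin{proof}
Apply lemma \ref{lem:prop} for $b=1,\ldots,d$ in turn, passing at step $b$ to a disjoint subspace of dimension $(c_0E^5)^{d-b}M$. All the forms remain diagonal, and the conclusions of the earlier steps are preserved by restriction.
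\end{proof}

\section{Proof of theorem \ref{thm:multi}}

The following proposition removes one block from every form simultaneously. It does not increase the number of forms.

\begin{proposition}\label{prop:peel}
Let $g_1,\ldots,g_E$ be multi-diagonal forms on $(\Q^N)^m$ of odd degrees $\le d$, each involving at most $k$ blocks. Suppose that
\begin{equation}\label{eq:peel}
N\ge\left(c_0(EM^{k-1})^5\right)^dM.
\end{equation}
Then there are disjoint subspaces $W_1,\ldots,W_m\subset\Q^N$, each of dimension $M$, with the following property. The restriction of each $g_i$ to $W_1\times\ldots\times W_m$ is either zero, or divisible by a multi-diagonal form of odd degree which involves at most $k-1$ blocks.
\end{proposition}

\begin{proof}
We choose $W_1,\ldots,W_m$ in this order. Suppose that $W_1,\ldots,W_{l-1}$ have been chosen, and write $y_{l',1},\ldots,y_{l',M}$ for the coordinates on $W_{l'}$. Let $g$ be one of our forms whose last block is $l$. Thus $g$ has the shape \eqref{eq:multi}, with $l_q=l$ and $q\le k$. The basis vectors of each $W_{l'}$ have disjoint supports, so restricting the earlier blocks gives
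\begin{equation}\label{eq:expand}
g=\sum_{j_1,\ldots,j_{q-1}=1}^M y_{l_1,j_1}^{b_1}\cdots y_{l_{q-1},j_{q-1}}^{b_{q-1}}\;g_{j_1,\ldots,j_{q-1}}(x_l),
\end{equation}
where each $g_{j_1,\ldots,j_{q-1}}$ is a diagonal form of degree $b_q$. As $g$ varies, at most $EM^{k-1}$ diagonal forms in $x_l$ arise in this way. Let $W_l$ be the subspace which corollary \ref{cor:prop} provides for them.

Consider the restriction of \eqref{eq:expand} to $x_l\in W_l$. If $b_q$ is odd, it is zero. If $b_q$ is even, all the forms $g_{j_1,\ldots,j_{q-1}}$ restrict to scalar multiples of one form $\pi(y_l)$. Hence $g$ restricts to $g'\pi$, where $g'$ is multi-diagonal and involves the blocks $l_1,\ldots,l_{q-1}$. The degree of $g'$ is $\deg g-b_q$, which is odd. In particular this case does not occur when $q=1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:multi}]
We show by induction on $k$ that the theorem holds with an integer constant $C_k=C_k(d)$. For $k=1$, apply proposition \ref{prop:peel} with $M=1$, which requires $N\ge c_0^dE^{5d}$. All the forms vanish on $W_1\times\ldots\times W_m$, so any nonzero vectors $v_l\in W_l$ will do.

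For $k\ge2$, apply the proposition with $M=C_{k-1}E^{e_{k-1}}$. It leaves us with at most $E$ multi-diagonal forms of odd degrees on $W_1\times\ldots\times W_m\cong(\Q^M)^m$, each involving at most $k-1$ blocks. By induction they have a common zero with all blocks nonzero, and this is a zero of the original forms.

The right side of \eqref{eq:peel} is a constant depending on $d$, times $E$ raised to the power
\[
5d+\bigl(5d(k-1)+1\bigr)e_{k-1}\le5dk\,e_{k-1}=e_k.
\]
Here we used $5d+e_{k-1}\le5d\,e_{k-1}$. This completes the induction.
\end{proof}

\section{Proof of theorem \ref{thm:lift}}

We construct model systems which allow any vector to be corrected to a zero. We then show that a strong tower restricts to these models.

\subsection{The model systems}

For $b\ge1$, define a form of degree $b$ in $b+2$ variables by
\[
\psi_b(z_0,\ldots,z_{b-1},u,v)=\sum_{i=0}^{b-1}z_iu^iv^{b-1-i}.
\]
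We will solve the equation $\psi_b=a$ in two ways.

\begin{lemma}\label{lem:psi}
We have $\psi_b(a,0,\ldots,0,1)=a$. If $K$ is a number field, $q,P$ are positive integers, and $a\in q^{-1}\cO_K$ satisfies $|a|\le\gamma P^b$, then $\psi_b=a$ has a solution whose entries lie in $q^{-1}\cO_K$ and have size $O_{K,q,\gamma}(P)$.
\end{lemma}

\begin{proof}
The first claim is immediate. For the second, take $u=P$ and $v=1$. The coordinates of $qa$ in a fixed integral basis of $\cO_K$ are integers of size $O(P^b)$. Expand each of them in base $P$ with $b$ digits, letting the leading digit be any integer of size $O(P)$. Collecting the digits gives $qz_0,\ldots,qz_{b-1}$.
\end{proof}

\begin{proposition}\label{prop:model}
Let $1\le j\le d$, $s\ge1$ and $m\ge0$. There are an integer $m'>m$, bounded by a polynomial in $s+m$ which depends only on $d$, and a nonzero $s$-tuple $\Phi$ of forms of degree $j$ on $K^{m'}\supset K^m$, with the following property. Let $F$ be an $s$-tuple of forms of degree $j$ on $K^n$, and let $\iota:K^{m'}\to K^n$ be a linear map with $F\circ\iota=\Phi$. Then $K^n$ can be corrected along $\iota(K^{m'})$ into
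\[
\{y\in K^n: F\text{ vanishes on }\iota(K^m)+Ky\}.
\]
\end{proposition}

\begin{proof}
We define coordinate spaces $U_{j+1},U_j,\ldots,U_1$ in this order, starting with $U_{j+1}=K^m$. Write $U_{>b}=U_{b+1}\oplus\ldots\oplus U_{j+1}$, and let $\mathcal M_b$ be the set of monomials of degree $j-b$ in the coordinates of $U_{>b}$. The coordinates of $U_b$ consist of one $(b+2)$-tuple $z_{a,\mu}$ for each $1\le a\le s$ and each $\mu\in\mathcal M_b$. Put $K^{m'}=U_{>0}$. Each of the $j$ steps increases the dimension polynomially, which gives the bound on $m'$. Define
\[
\Phi_a=\sum_{b=1}^j\sum_{\mu\in\mathcal M_b}\mu\cdot\psi_b(z_{a,\mu})\qquad(1\le a\le s).
\]
These forms vanish on $K^m$, and they are nonzero because $\mathcal M_j=\{1\}$. For $t\in U_{>b}$, $z\in U_b$ and an indeterminate $\tau$, we have
\begin{equation}\label{eq:model}
\Phi_a(t+\tau z)=\Phi_a(t)+\tau^b\sum_{\mu\in\mathcal M_b}\mu(t)\psi_b(z_{a,\mu}).
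\end{equation}

For $0\le b\le j$, let $X_b$ be the set of $y\in K^n$ such that
\[
F(\iota t+\tau y)\equiv\Phi(t)\pmod{\tau^{b+1}}\qquad\text{identically in }t\in U_{>b}.
\]
Then $X_0=K^n$, and $X_j$ is the set in the statement. So it suffices to correct $X_{b-1}$ into $X_b$ along $\iota(U_b)$, for $1\le b\le j$.

Let $R_a(t',y)$ be the coefficient of $\tau^b$ in $F_a(\iota t'+\tau y)$. It has degree $j-b$ in $t'$ and degree $b$ in $y$. For $t\in U_{>b}$ we may therefore write $R_a(t,y)=\sum_{\mu\in\mathcal M_b}\mu(t)R_{a,\mu}(y)$, where the $R_{a,\mu}$ are fixed forms of degree $b$. If $y\in X_{b-1}$, then
\[
F_a(\iota t'+\tau y)\equiv\Phi_a(t')+\tau^bR_a(t',y)\pmod{\tau^{b+1}}
\]
identically in $t'\in U_b\oplus U_{>b}$. Substituting $t'=t+\tau z$ and using \eqref{eq:model} gives
\[
F_a\bigl(\iota t+\tau(y+\iota z)\bigr)\equiv\Phi_a(t)+\tau^b\sum_{\mu\in\mathcal M_b}\mu(t)\bigl(\psi_b(z_{a,\mu})+R_{a,\mu}(y)\bigr)\pmod{\tau^{b+1}}.
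\]
Hence $y+\iota z\in X_b$ whenever
\[
\psi_b(z_{a,\mu})=-R_{a,\mu}(y)\qquad\text{for all }a,\mu.
\]

These equations have disjoint sets of variables. The first part of lemma \ref{lem:psi} gives a solution $z$ which is polynomial in $y$. If $K$ is a number field and $y$ lies in a fixed lattice with $|y|\le P$, then the values $R_{a,\mu}(y)$ have a fixed common denominator and size $O(P^b)$. The second part of the lemma, applied with $\lceil P\rceil$, gives a solution $z$ with a fixed denominator and size $O(P)$. This verifies both conditions of definition \ref{def:correct}.
\end{proof}

\subsection{Finding the models in a strong tower}

Let $\cF=(\cF_1,\ldots,\cF_h)$ be a tower. Put $m_{h+1}=0$. For $i=h,\ldots,1$, apply proposition \ref{prop:model} with $(j,s,m)=(d_i,s_i,m_{i+1})$, and denote the resulting integer and model by $m_i$ and $\Phi^{(i)}$. We obtain a flag
\[
0\subset K^{m_h}\subset\ldots\subset K^{m_1}.
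\]
Since $h\le d$, there are $C',D'$ depending only on $d$ with
\begin{equation}\label{eq:sizes}
m_i\le C'(s_i+\ldots+s_h)^{D'}.
\end{equation}
It is important that this bound does not involve $s_1,\ldots,s_{i-1}$, which may be much larger than the strength of $\cF_i$.

\begin{lemma}\label{lem:universal}
There are $C,D$, depending only on $d$, with the following property. If $\cF$ is admissible with parameter $r$ and absolutely $(C,D,r)$-strong, then there are a linear map $\iota:K^{m_1}\to K^n$ and scalars $\lambda_1,\ldots,\lambda_h\in K^\times$ such that
\[
\cF_i\circ\iota|_{K^{m_i}}=\lambda_i\Phi^{(i)}\qquad(1\le i\le h).
\]
\end{lemma}

\begin{proof}
Regard $\iota$ as a variable tuple of vectors $(v_1,\ldots,v_{m_1})$. Let $\cT_i$ be the tuple of coefficients of the forms $f(t_1v_1+\ldots+t_{m_i}v_{m_i})$, for $f\in\cF_i$, viewed as polynomials in $t$. It consists of at most $s_im_i^d$ forms of degree $d_i$ in $\iota$.

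The absolute relative strength of $\cT_i$ in the tower $\cT=(\cT_1,\ldots,\cT_h)$ is at least that of $\cF_i$ in $\cF$. To see this we argue as in \cite[Section 3.2]{LSZ}, and substitute $v_a=\alpha_ax$ for scalars $\alpha_a$. The coefficient of $t^e$ attached to a form $f$ becomes $\binom{\deg f}{e}\alpha^ef(x)$. Thus the lower layers of $\cT$ are sent into the ideal of the lower layers of $\cF$. For general $\alpha$, a given nontrivial combination of $\cT_i$ is sent to a nontrivial combination of $\cF_i$. So a decomposition of the former yields one of the latter, with no more terms. In view of \eqref{eq:sizes}, we can choose $C,D$ so that $\cT$ is absolutely $(C_0,D_0,r)$-strong, with $C_0,D_0$ as in theorem \ref{thm:LSZ}(2).

On the space of $s_i$-tuples of forms of degree $d_i$ on $K^{m_i}$, choose a basis of linear functionals $\ell_0,\ell_1,\ldots$ such that $\ell_0(\Phi^{(i)})=1$ and the others vanish at $\Phi^{(i)}$. Applying these to $\cF_i\circ\iota|_{K^{m_i}}$ gives a new basis $(g_i,\cG_i)$ for the span of $\cT_i$, where the form $g_i$ comes from $\ell_0$. On the zero locus of $\cG_i$ we have
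\[
\cF_i\circ\iota|_{K^{m_i}}=g_i(\iota)\,\Phi^{(i)}.
\]

Deleting forms from a tower cannot lower the relative strength of any layer. So $\cG=(\cG_1,\ldots,\cG_h)$ is absolutely $(C_0,D_0,r)$-strong, and it is admissible because it has the same degrees as $\cF$. By theorem \ref{thm:LSZ}(2), the ideal $(\cG)$ is prime over $\overline K$ and the $K$-points of $Z(\cG)$ are dense.

We have $g_i\notin(\cG)$. Otherwise, by comparing degrees, a nontrivial combination of $\cT_i$ would lie in the ideal of the lower layers, so $\cT_i$ would have relative strength zero. As $(\cG)$ is prime, $g_1\cdots g_h$ does not vanish identically on $Z(\cG)$. Choose a $K$-point $\iota$ of $Z(\cG)$ at which it is nonzero, and put $\lambda_i=g_i(\iota)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:lift}]
Take $\iota$ from lemma \ref{lem:universal}, and rescale the layers so that every $\lambda_i=1$. Put $W_i=\iota(K^{m_i})$ for $1\le i\le h+1$, and let $W=W_1$. By \eqref{eq:sizes}, $\dim W\le C'|\cF|^{D'}$. For $0\le i\le h$ let
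\[
Y_i=\{y\in K^n:\cF_1,\ldots,\cF_i\text{ vanish on }W_{i+1}+Ky\}.
\]
Then $Y_0=K^n$ and $Y_h=Z(\cF)(K)$.

Proposition \ref{prop:model} corrects any vector $y$ along $W_i$ to a vector $y'$ such that $\cF_i$ vanishes on $W_{i+1}+Ky'$. This subspace is contained in $W_i+Ky$. So if $y\in Y_{i-1}$, the lower layers vanish on it as well, and $y'\in Y_i$. Hence $Y_{i-1}$ can be corrected into $Y_i$ along $W_i\subset W$. Composing these corrections for $i=1,\ldots,h$ proves the theorem.
\end{proof}

\end{document}
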